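\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{esint}
\usepackage{enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\title[Local Laws and Gibbs Measures for Riesz Gases]{Riesz Gases in the Long-Range Regime $0<s<d$: Local Laws and Existence of Gibbs Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Et}{\mathcal{E}_{\mathrm{tot}}}
\newcommand{\Reg}{\mathcal{G}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\Tl}{\mathcal{T}}
\newcommand{\z}{\mathfrak{z}}
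\newcommand{\Conf}{\mathrm{Conf}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We consider the Riesz gas with pair potential $|x|^{-s}$ in $\R^d$, for all $d\ge1$, all $0<s<d$ and all positive temperatures. We prove local laws in the bulk, valid down to the microscopic scale. This includes the sub-Coulomb range $s<d-2$, which had remained open. We also bound the potential and the correlation functions uniformly in the number of particles. The proof is based on an Euler-Lagrange inequality obtained by relocating particles at random; it uses neither a screening construction nor a maximum principle. As the volume tends to infinity, a subsequence converges to a point process on $\R^d$. Every such limit is shown to satisfy the grand-canonical Dobrushin-Lanford-Ruelle equations for an explicit renormalized potential. In particular, no such limit is number rigid.
\end{abstract}

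\maketitle
\tableofcontents

\section{Introduction} \label{secintro}
In classical statistical mechanics, the {\em Riesz gas} is a system of $N$ particles in $\R^d$ which repel each other through the potential $g(x)=|x|^{-s}$ and move in a neutralizing background of density $m$ (see \S\ref{secphys}, the survey~\cite{lewin} and the lecture notes~\cite{serfaty}). Its energy is
\beq \label{Hdef}
H(x_1,\ldots,x_N)=\sum_{i<j} g(x_i-x_j)-\sum_i (g*m)(x_i)+\frac12\int (g*m)\,m\,dx\:.
\eeq
At inverse temperature $\beta$, the free energy is minimized by the Gibbs measure, whose density is proportional to $e^{-\beta H}$. We are concerned with the {\em long-range regime} $0<s<d$, where $g$ is not integrable at infinity. Two basic questions arise. Does the energy in a bounded region obey bounds which are independent of $N$ ({\em local laws})? Does the limit $N\to\infty$ give a Gibbs measure in the sense of Dobrushin, Lanford and Ruelle (DLR)? We answer both questions affirmatively for all $d$, all $0<s<d$ and all $\beta>0$.

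Let us describe what was known. For $s>d$, both questions are answered by Ruelle's superstability estimates~\cite{ruelle}. Their long-range counterparts are among the main open problems discussed in~\cite{lewin}. For the Coulomb interaction $s=d-2$, local laws were proved on mesoscopic scales in the plane in~\cite{leble1,bbny}, and down to the microscopic scale in all dimensions by Armstrong and Serfaty~\cite{as}. Thoma~\cite{thoma1,thoma2} obtained microscopic density estimates for the Coulomb gas and showed that it is not number rigid if $d\ge3$. Boursier~\cite{boursier1,boursier2} treated the Riesz gas on the circle, and Peilen and Serfaty~\cite{ps} proved local laws for $d-2<s<d$ in every dimension. In higher dimensions, all these works use that $g$ is the fundamental solution of a second-order elliptic operator, in $\R^d$ or, after the extension of~\cite{cs}, in $\R^{d+1}$. This structure is lost if $s<d-2$, and to our knowledge no local law on microscopic scales was available in this range. DLR equations were derived for the logarithmic interaction in dimensions one and two~\cite{dhlm,leble2}, and by Dereudre and Vasseur~\cite{dv} for limits of periodic Riesz gases with $d-1<s<d$. The latter authors also constructed a limit which is not number rigid. We know of no corresponding result for $0<s\le d-1$ with $s\ne d-2$.

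Our results are as follows. Let $\En_z(R)$ be the energy in a ball of radius $R\ge1$ around a point $z$ in the bulk (see Definition~\ref{deflocal}). Theorem~\ref{thmlocal} implies that
\[ \PP\big(\En_z(R)>E\big)\le e^{-c\beta E}\qquad\text{for all } E\ge C_\beta\,R^d\:, \]
with constants independent of $N$. Next, the difference of the smoothed potential at two points of the bulk has Gaussian tails, however far apart the points are (Theorem~\ref{thmpot}), and all correlation functions are bounded (Corollary~\ref{corcorr}). Finally, every limit as $N\to\infty$ is a grand-canonical Gibbs measure for a potential which is given by an explicit formula (Definition~\ref{defren} and Theorem~\ref{thmgibbs}). Hence, given the particles outside a bounded set, the law of the particles inside is equivalent to a Poisson process.

The strategy is taken from the work of Finster and Langer~\cite{fl} on causal variational principles. They minimize a pair interaction on an increasing sequence of compact sets and normalize the Lagrange multiplier to one. The Euler-Lagrange equations state that the potential is minimal on the support of the minimizer. From this they deduce local mass bounds which are uniform along the sequence~\cite[Lemma~4.1]{fl}, and a vague limit then solves the Euler-Lagrange equations in infinite volume. Their argument needs a non-negative interaction with integrable decay. In our situation, the potential is the difference of two terms which diverge as $N\to\infty$, so that no contribution can be dropped because of its sign. We therefore apply the Euler-Lagrange equations on every length scale. At positive temperature they take the form of an inequality: it is unlikely that much energy can be gained by relocating a random fraction of the particles in a ball (Proposition~\ref{prpEL}). A first application shows that the potential is nearly constant in the mean (Lemma~\ref{lemflat}). Once this is known, the far field hardly couples to the charge in the ball, and a second application bounds the local energy (Proposition~\ref{prpstep}). In infinite volume, the normalization of the Lagrange multiplier reappears as the condition~\eqref{Wnorm}, which fixes the additive constant in the potential.

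Several other ingredients have precedents. The descent from large to small scales is the scheme of~\cite{leble1,bbny,as,ps}, and our descent step is modeled on the use of Caccioppoli inequalities in elliptic regularity theory. Comparing energy and entropy under a random displacement of particles is the principle behind the isotropic averaging in~\cite{thoma1}. Decompositions of $g$ into positive definite kernels are classical (see~\cite{hs}, and~\cite{hrs} for a recent use with general $s$). The passage from canonical to grand-canonical equations goes back to~\cite{georgii}, and exchanging a particle with a distant one is also the mechanism for non-rigidity in~\cite{dv,thoma2}.

We do not treat the logarithmic case $s=0$, the edge of the system, or the uniqueness of the limit. For $s\ge d-2$, the papers~\cite{as,ps} work with a different local energy and contain further results, such as the almost additivity of the free energy, which we do not recover.

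Here is an outline. Section~\ref{secback} contains the physical context (\S\ref{secphys}) and the terminology for point processes (\S\ref{secpp}). In Section~\ref{secfinite} we introduce the finite systems (\S\ref{secdef}), bound their total energy (\S\ref{secglobal}) and derive the Euler-Lagrange inequality (\S\ref{secEL}). In Section~\ref{seclocal} the local laws are proved (\S\ref{secreg}--\S\ref{secdescent}) and applied to the potential and the correlation functions (\S\ref{secpot}). Section~\ref{secinf} is devoted to infinite volume: we construct the limit (\S\ref{seclimit}), identify its potential (\S\ref{secren}) and derive the DLR equations (\S\ref{secDLR}). Two kernel estimates are proved in Appendix~\ref{app}.

\section{Physical Background and Preliminaries on Point Processes} \label{secback}
\subsection{Physical Context} \label{secphys}
For $d=3$ and $s=1$, the energy~\eqref{Hdef} describes the one-component plasma, or {\em jellium}, a basic model for charged matter. Other exponents arise, for example, when charges are confined to a subspace. The smaller $s$ is, the more strongly distant regions are coupled. A charge density of order one in a ball of radius $R$ creates a potential of order $R^{d-s}$ and has energy of order $R^{2d-s}$, much larger than the volume. One expects that the particles arrange themselves so as to cancel the background on large scales. Then the energy is proportional to the volume, and each particle feels a potential of order one. The results of this paper confirm this picture. They are also needed to give a meaning to the infinite system, because the sum defining its potential is not absolutely convergent.

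\subsection{Gibbs Point Processes} \label{secpp}
Let $\Conf$ be the set of Radon measures on $\R^d$ with values in $\{0,1,\ldots,\infty\}$. With the vague topology it is a Polish space. A {\em point process} is a probability measure on $\Conf$. Sums over $x\in\omega$ run over the atoms of $\omega$, counted with multiplicity. The {\em correlation functions} $\rho_n$, if they exist, are defined by
\[ \EE\sum_{x_1,\ldots,x_n\in\omega}^{\ne}f(x_1,\ldots,x_n)=\int f\,\rho_n\,dx_1\cdots dx_n\:, \]
where the sum is over $n$-tuples of different particles.

Suppose that a potential $W(x,\omega)\in(-\infty,\infty]$ is defined for all $\omega$ in a set of full measure which is invariant under adding or removing a point, and that
\beq \label{cocycle}
W(x,\omega+\delta_y)=W(x,\omega)+g(x-y)\:.
\eeq
The point process satisfies the {\em grand-canonical DLR equations} for $W$ if, for every bounded Borel set $A$, the conditional law of $\omega|_A=\sum_i\delta_{x_i}$ given $\omega|_{A^c}$ has a density proportional to
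\beq \label{DLR}
\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iW(x_i,\omega|_{A^c})\Big)
\eeq
with respect to the Poisson process of intensity one on $A$. The chemical potential is included in $W$. We shall obtain~\eqref{DLR} from the Georgii-Nguyen-Zessin equation~\cite{georgii,nz}
\beq \label{GNZ}
\EE\sum_{x\in\omega}f(x,\omega-\delta_x)=\EE\int f(x,\omega)\,e^{-\beta W(x,\omega)}\,dx\qquad\text{for all measurable } f\ge0\:.
\eeq
Following~\cite{gp}, a point process is called {\em number rigid} if for every bounded Borel set $A$, the number $\omega(A)$ is almost surely a function of $\omega|_{A^c}$.

\section{Riesz Gases in Finite Volume} \label{secfinite}
\subsection{Basic Definitions} \label{secdef}
We fix $d\ge1$, $0<s<d$ and a parameter $M\ge1$, and we set
\[ \alpha:=(d-s)/2\:. \]
The letters $c,C$ denote positive constants which depend only on $d,s,M$ and may change from line to line. Further dependencies are indicated by subscripts. We write $B_R(z)$ for open balls, $B_R:=B_R(0)$ and $\sigma(f):=\int f\,d\sigma$. A function is identified with the measure of which it is the density. For a kernel $K$ we put $D_K(\sigma,\sigma'):=\iint K(x-y)\,d\sigma(x)\,d\sigma'(y)$.

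\begin{Def} \label{defsystem}
A {\bf Riesz system} consists of an integer $N\ge1$, numbers $\beta>0$ and $L\ge1$, and measurable functions $m,\tau:\R^d\to[0,\infty)$ such that
\begin{itemize}[leftmargin=2.5em]
\item[\rm (i)] $\tau\le1$, \ $m\le M\tau$, \ $\int m=N$ \ and \ $\int\tau\le MN$,
\item[\rm (ii)] $\tau=1$ and $m\ge1/M$ on $B_{2L}$, \ and \ $N\le ML^d$.
\end{itemize}
The ball $B_L$ is called the {\bf bulk}. The {\bf Gibbs measure} is the probability measure
\[ d\PP=Z^{-1}\,e^{-\beta H(x_1,\ldots,x_N)}\prod_{i=1}^N\tau(x_i)\,dx_i\:. \]
\end{Def}
No regularity of $m$ or $\tau$ is assumed. There are two standard examples. Jellium in a domain $\Omega$ of volume $N$ is the case $m=\tau=1_\Omega$; here $\Omega$ must contain a ball around the origin of radius comparable to $N^{1/d}$. The second example is the gas in a confining potential $V$, with weight $\exp(-\beta N^{-s/d}(\sum_{i<j}g(x_i-x_j)+N\sum_iV(x_i)))$. Let $\mu$ be its equilibrium measure, so that $\zeta:=g*\mu+V-\text{const}$ is non-negative and vanishes on the support of $\mu$. Assume that $\mu$ has a bounded density which is bounded below near a point $x_0$, and that $e^{-\zeta}$ is integrable. In the coordinates $N^{1/d}(x-x_0)$, and for large $N$, this is a Riesz system with $m=\mu(x_0+N^{-1/d}\,\cdot\,)$ and $\tau=\exp(-\beta N^{1-s/d}\zeta(x_0+N^{-1/d}\,\cdot\,))$.

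The particles, the total charge and the potential are denoted by
\[ \omega:=\sum_i\delta_{x_i}\:,\qquad\nu:=\omega-m\:,\qquad U:=g*\nu\:. \]
Let $\gamma_t(x):=(2\pi t)^{-d/2}e^{-|x|^2/2t}$, and write $\sigma_t:=\gamma_t*\sigma$ for a finite signed measure $\sigma$. By scaling, $g=c_0\int_0^\infty t^{\alpha-1}\gamma_{2t}\,dt$ for some $c_0>0$. We split $g=k^T+G^T$ with
\[ k^T:=c_0\int_0^Tt^{\alpha-1}\gamma_{2t}\,dt\:,\qquad G^T:=c_0\int_T^\infty t^{\alpha-1}\gamma_{2t}\,dt\:, \]
and abbreviate $k:=k^1$ and $G:=G^1$. Then
\[ 0\le k\le C\,g\,e^{-|x|^2/8}\:,\qquad k\ge c\,g\ \text{ for } |x|\le1\:,\qquad 0\le G\le G(0)<\infty\:. \]
Thus $k$ is integrable, and $G$ is smooth. The finiteness of $G(0)$ uses that $s>0$. Moreover,
\beq \label{DG}
D_G(\sigma,\sigma')=c_0\int_1^\infty t^{\alpha-1}\,\langle\sigma_t,\sigma'_t\rangle_{L^2}\,dt\:,
\eeq
so that $D_G$ is positive semi-definite. Since $G\le g$, we also have
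\beq \label{Dqq}
D_G(f,f)\le C\,\|f\|_\infty^{s/d}\qquad\text{if } \|f\|_{1}\le1\:.
\eeq
The {\em smoothed potential} and the {\em local particle number} are
\[ u:=G*\nu\:,\qquad\Nl(z):=\int e^{-|x-z|}\,d\omega(x)\:. \]

\begin{Def} \label{deflocal}
For $R\ge1$, the {\bf local energy} in the ball $B=B_R(z)$ is
\begin{align*}
\En_z(R):=\omega(B)&+\sum_{x_i\in B}\ \sum_{j\ne i,\ |x_i-x_j|\le1}g(x_i-x_j)\\
&+\int_1^{R^2}t^{\alpha-1}\int_B\nu_t^2\,dx\,dt+R^s\inf_{b\in\R}\Big(\fint_B|U-b|\,dx\Big)^2\:.
\end{align*}
\end{Def} \noindent
The last three terms account for distances below one, distances between one and $R$ (compare~\eqref{DG}), and the far field. The first three terms are increasing in $R$, and $\En_z(r)\le C\En_z(r')$ whenever $r\le r'\le2r$.

In sums over $Q$, this letter runs through the half-open cubes of diameter one of a fixed grid. As $g\ge1$ on the unit ball,
\beq \label{cubes}
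\sum_{Q\subset B_R(z)}\omega(Q)^2\le\En_z(R)\:.
\eeq
For $\ell\ge1$ we have $k*1_{B_\ell}\le Ce^{-|x|/\ell}$. Together with the Schwarz inequality, this gives
\beq \label{short}
\fint_{B_\ell(z)}|k*\nu|\le\frac{C}{\ell^d}\int e^{-|x-z|/\ell}\,d|\nu|(x)\le\frac{C}{\ell^{d/2}}\Big(\sum_Q|\nu|(Q)^2\,e^{-\dist(z,Q)/\ell}\Big)^{1/2}.
\eeq
For $\ell=1$, the middle term also dominates $\Nl(z)$.

Smooth averages of $\nu$ are controlled by the weighted oscillation
\[ \Tl(R,b):=\int|U-b|\,w_R\,dx\:,\qquad w_R(x):=R^{-d}\,(1+|x|/R)^{-d-2\alpha}\:. \]
The following lemma is proved in Appendix~\ref{app}.
\begin{Lemma} \label{lemkernel}
Let $R>0$ and $b\in\R$. For every Schwartz function $\varphi$,
\beq \label{K1}
\big|\nu\big(\varphi(\cdot/R)\big)\big|\le C_\varphi\,R^s\,\Tl(R,b)\:,
\eeq
where $C_\varphi$ is uniform on bounded subsets of Schwartz space. Moreover, there are bounded functions $V^t$ with $G^t*\nu=\gamma_t*V^t$ such that for $0<\delta\le1$ and $\delta R^2/4\le t\le R^2$,
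\beq \label{K2}
\begin{split}
R^{2\alpha}|\nu_t(x)|+|V^t(x)-b|+|G^t*\nu(x)-b|&+R\,|\nabla G^t*\nu(x)|\\
&\le C_\delta\,(1+|x|/R)^{2d}\,\Tl(R,b)\:.
\end{split}
\eeq
\end{Lemma}

\subsection{A Bound for the Total Energy} \label{secglobal}
We set
\[ \Et:=N+\sum_{i\ne j}k(x_i-x_j)+D_G(\nu,\nu)\:. \]
\begin{Lemma} \label{lemglobal}
If $E\ge C(1+1/\beta)N$, then $\PP(\Et>E)\le e^{-\beta E/4}$. For all $z\in\R^d$ and $r\ge1$,
\beq \label{globalbound}
\En_z(r)+r^s\Big(\fint_{B_r(z)}\big(|u|+|k*\nu|\big)\Big)^2+u(z)^2+\Nl(z)^2\le C\,\Et\:.
\eeq
\end{Lemma}
\begin{proof}
Splitting $g=k+G$ in~\eqref{Hdef} and using that $k*m$ and $G(0)$ are bounded, we get $H\ge\Et/2-CN$. For independent points with density $m/N$, the expectation of $H$ equals $-D_g(m,m)/2N\le0$. Hence $\tau\ge m/M$ and Jensen's inequality give $Z\ge(N/M)^N$. Since $\int\tau\le MN$, it follows that $\PP(\Et>E)\le M^{2N}e^{-\beta(E/2-CN)}$. This proves the first claim.

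We have $\sum_Q|\nu|(Q)^2\le C\Et$. Thus~\eqref{short} bounds the terms in~\eqref{globalbound} which involve $k*\nu$ or $\Nl$. Next, $|\int u\,df|^2\le D_G(f,f)\,\Et$. We apply this with $f=\delta_z$ and, using~\eqref{Dqq}, with $f=\operatorname{sign}(u)\,1_{B_r(z)}/|B_r|$. This bounds the terms involving $u$, and therefore also the last term of $\En_z(r)$. The other terms of $\En_z(r)$ are at most $C\Et$ by the lower bound on $k$ and by~\eqref{DG}.
\end{proof}

\subsection{The Euler-Lagrange Inequality} \label{secEL}
Let $z\in\R^d$, $R\ge1$ and
\[ \chi(x):=e^{-|x-z|^2/2R^2}\:. \]
We vary a configuration by removing each particle $x_i$ with probability $\theta\chi(x_i)$ and inserting it again with a probability density $q$. Here $\theta\in(0,1]$ and $q$ are deterministic. We introduce the random quantities
\begin{align}
\sigma^q&:=\chi\,\omega-\omega(\chi)\,q\:,\qquad\qquad S(q):=\omega(\chi)+R^d\,\omega\big(q/\tau+k*q\big)\:, \notag\\
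\Gamma(\theta,q)&:=\frac\theta2\sum_{i\ne j}\chi(x_i)\,k(x_i-x_j)+\theta\,D_G(\sigma^q,\nu)-\frac{\theta^2}{2}\,D_G(\sigma^q,\sigma^q)\:, \label{gain}
\end{align}
with the convention $0/0=0$. Up to an error of the order of the volume, $\Gamma$ is a lower bound for the mean energy gained by the variation.

\begin{Prp}[\bf Euler-Lagrange inequality] \label{prpEL}
Let $\Lambda\ge1$, and let $q$ be a probability density with $q\le\Lambda R^{-d}\tau$. Then for all $\theta\in(0,1]$ and $y\in\R$,
\[ \PP\big(S(q)\le\Lambda R^d\ \text{ and }\ \Gamma(\theta,q)\ge y\big)\le\exp\big(-\beta y+C_\Lambda(1+\beta)R^d\big)\:. \]
\end{Prp}
\begin{proof}
Given $X=(x_1,\ldots,x_N)$, let $X'=(x_1',\ldots,x_N')$ have independent entries with laws
\[ \pi_i:=(1-p_i)\,\delta_{x_i}+p_i\,q\:,\qquad p_i:=\theta\chi(x_i)\:. \]
We denote the expectation over $X'$ by $\EE'$. For a single particle, this Markov kernel maps the measure $\tau$ to
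\[ (1-\theta\chi)\,\tau+\theta\,\tau(\chi)\,q\le e^f\tau\:,\qquad\text{where } f:=(2\pi)^{d/2}R^d\,q/\tau\le C\Lambda\:. \]
Consequently, by Jensen's inequality,
\[ Z\ge\int\EE'\Big[e^{-\beta H(X')-\sum_if(x_i')}\Big]\,d\tau^{\otimes N}(X)\ge\int e^{-\beta\EE'H(X')-\EE'\sum_if(x_i')}\,d\tau^{\otimes N}(X)\:. \]
Dividing by $Z$, we obtain
\beq \label{jensen}
\EE\exp\Big(\beta\big(H(X)-\EE'H(X')\big)-\EE'\sum_if(x_i')\Big)\le1\:.
\eeq

Assume now that $S(q)\le\Lambda R^d$. Then $\EE'\sum_if(x_i')\le\omega(f)+C\Lambda\,\omega(\chi)\le C_\Lambda R^d$. We write $H=H_k+H_G$ according to $g=k+G$. Since $k\ge0$ and $1-(1-p_i)(1-p_j)\ge(p_i+p_j)/2$,
\begin{align*}
H_k(X)-\EE'H_k(X')\ge\frac12\sum_{i\ne j}p_i\,k(x_i-x_j)&-\omega(\chi)\,\omega(k*q)\\
&-\omega(\chi)^2D_k(q,q)-\omega(\chi)\,\|k*m\|_\infty\:.
\end{align*}
As $D_k(q,q)\le C\Lambda R^{-d}$, each of the subtracted terms is at most $C_\Lambda R^d$. Next, $\sum_i\pi_i-m=\nu-\theta\sigma^q$, and therefore
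\begin{align*}
H_G(X)&=\tfrac12D_G(\nu,\nu)-\tfrac12NG(0)\:,\\
\EE'H_G(X')&=\tfrac12D_G(\nu-\theta\sigma^q,\nu-\theta\sigma^q)-\tfrac12\sum\nolimits_iD_G(\pi_i,\pi_i)\:.
\end{align*}
Here $D_G(\pi_i,\pi_i)\ge(1-2p_i)\,G(0)$. Altogether, $H(X)-\EE'H(X')\ge\Gamma(\theta,q)-C_\Lambda R^d$. The claim follows from~\eqref{jensen} and Markov's inequality.
\end{proof}

\section{Local Laws} \label{seclocal}
We introduce the length
\[ r_\beta:=(1+1/\beta)^{1/(d-s)}\:, \]
which does not depend on $N$. The main result of this section is the following.

\begin{Thm}[\bf Local law] \label{thmlocal}
There are constants $c,C>0$, depending only on $d,s,M$, such that for every Riesz system and all $z\in B_L$, $R\ge r_\beta$ and $E\ge C(1+1/\beta)R^d$,
\beq \label{locallaw}
\PP\big(\En_z(R)>E\big)\le e^{-c\beta E}\:.
\eeq
Under the same conditions, every Schwartz function $\varphi$ satisfies
\beq \label{linstat}
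\PP\Big(\Big|\int\varphi\Big(\frac{x-z}{R}\Big)\,d\nu(x)\Big|>C_\varphi\sqrt{ER^s}\Big)\le e^{-c\beta E}\:.
\eeq
\end{Thm} \noindent
The proof is by descent through the dyadic scales and is finished in \S\ref{secdescent}.

\subsection{Regular Configurations} \label{secreg}
\begin{Def} \label{defreg}
Let $0<\eta\le1$. A pair $(R,E)$ is {\bf $\eta$-admissible} if
\[ 1\le R\le\eta L\qquad\text{and}\qquad\eta^{-1}(1+1/\beta)\,R^d\le E\le\eta\,R^{2d-s}\:. \]
A configuration is {\bf $(R,E)$-regular} at $z$ if $\En_z(2^jR)\le2^{jd}E$ for all integers $j\ge0$. This event is denoted by $\Reg_z(R,E)$.
\end{Def}
Until the end of the proof of Proposition~\ref{prpstep}, we fix a point of the bulk and translate it to the origin. Then $\tau=1$ and $m\ge1/M$ on $B_L$, and we omit the subscript $z$. We let $(R,E)$ be $\eta$-admissible and work on the event
\[ \Reg':=\Reg(2R,2^dE)\supset\Reg(R,E)\:. \]
We set
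\[ a:=\sqrt{E/R^s}\:,\qquad q_0:=\frac{\chi\,m}{m(\chi)}\:,\qquad b:=\int U\,q_0\,dx\:,\qquad\Tl:=\Tl(R,b)\:. \]
The number $a$ is the size of a potential which carries the energy $E$ on the scale $R$, and $b$ plays the role of a local Lagrange multiplier. Since $R\le L$, we have $cR^d\le m(\chi)\le CR^d$ and $q_0\le CR^{-d}\chi\,\tau$. Admissibility implies that
\beq \label{adm}
a\ge\eta^{-1/2}\:,\qquad aR^s\le\eta^{1/2}R^d\:,\qquad R^{d-s}\ge\eta^{-2}\:,\qquad(1+\beta)R^d\le\eta\,\beta E\:.
\eeq
In particular, $R$ is large if $\eta$ is small.

\begin{Lemma} \label{lemreg}
On $\Reg'$ the following estimates hold.
\begin{enumerate}[leftmargin=2.5em]
\item[\rm (a)] $\Tl\le Ca$, and $\int_{|x|\ge KR}|U-b|\,w_R\,dx\le CK^{-\alpha}a$ for all $K\ge1$.
\item[\rm (b)] $\omega(B_r)\le Cr^d$ for all $r\ge R$. Moreover, $|\nu(\chi)|\le CaR^s$ and $S(q_0)\le CR^d$.
\item[\rm (c)] $\int_{1/2}^{R^2}t^{\alpha-1}\int e^{-|x|/R}\,\nu_t^2\,dx\,dt\le CE$.
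\item[\rm (d)] If $T=\delta R^2\in[1,R^2]$, then $R^{-d}\int e^{-|x|/R}\,|k^T*\nu|\,dx\le C(1+\delta^{\alpha/2}a)$.
\item[\rm (e)] $\En(\ell)\le CE$ for all $\ell\in[1,R]$, and $|u(0)-b|+\Nl(0)\le C\sqrt E$.
\end{enumerate}
\end{Lemma}
\begin{proof}
On $\Reg'$ we have $\En(r)\le C(r/R)^dE$ for all $r\ge R$.

(a) Let $b_r$ be the mean of $U$ over $B_r$. The last term of $\En(r)$ gives $\fint_{B_r}|U-b_r|\le Ca(r/R)^\alpha$ for $r\ge R$. The same bound follows for $|b_{2r}-b_r|$. Summing a geometric series, we get
\beq \label{growth}
\fint_{B_r}|U-b_R|\le Ca\,(r/R)^\alpha\qquad\text{for } r\ge R\:.
\eeq
Since $q_0\le CR^{-d}\chi$, this implies $|b-b_R|\le Ca$. So~\eqref{growth} also holds with $b$ in place of $b_R$. Summation over dyadic annuli gives~(a), and more generally $\Tl(r,b)\le Ca(r/R)^\alpha$ for $r\ge R$.

(b) By~\eqref{K1} and~\eqref{adm}, $|\nu(e^{-|\cdot|^2/2r^2})|\le Car^s(r/R)^\alpha\le Cr^d$ for $r\ge R$. This proves the first two claims. The third follows from the first, because $q_0/\tau+k*q_0\le CR^{-d}e^{-|x|/R}$.

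(c) For the range $t\ge1$, we sum the bounds on $\En(2^jR)$. Similarly, \eqref{cubes} and $R^d\le E$ give
\beq \label{cubesum}
\sum_Q|\nu|(Q)^2\,e^{-\dist(0,Q)/R}\le CE\:.
\eeq
This settles the range $\frac12\le t\le1$, where $\nu_t(x)^2\le C\sum_Q|\nu|(Q)^2e^{-2\dist(x,Q)}$.

(d) The contribution of $k*\nu$ is at most $C$ by~(b). The remainder is $c_0\int_1^Tt^{\alpha-1}\gamma_t*\nu_t\,dt$. For $t\le R^2$ we have $\gamma_t*e^{-|\cdot|/R}\le Ce^{-|\cdot|/R}$. By the Schwarz inequality and~(c), the remainder therefore contributes at most $CR^{-d}(T^\alpha R^d)^{1/2}E^{1/2}=C\delta^{\alpha/2}a$.

(e) Let $f$ be the uniform probability measure on $B_\ell$, or let $f=\delta_0$ and $\ell=1$. For $1\le t\le R^2$ we have $\int f_t^2\,e^{|x|/R}\,dx\le C\|f_t\|_\infty\le C\max(\ell,\sqrt t)^{-d}$. Thus~(c) and the Schwarz inequality give
\[ \int\big|(G-G^{R^2})*\nu\big|\,df\le C\sqrt E\,\Big(\int_1^\infty t^{\alpha-1}\max(\ell,\sqrt t)^{-d}\,dt\Big)^{1/2}\le C\sqrt E\,\ell^{-s/2}\:. \]
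On $B_R$ we have $|G^{R^2}*\nu-b|\le Ca\le C\sqrt E\,\ell^{-s/2}$ by~\eqref{K2} and~(a). Finally, \eqref{short} and~\eqref{cubesum} yield $\fint_{B_\ell}|k*\nu|\le C\sqrt E\,\ell^{-d/2}$ and $\Nl(0)\le C\sqrt E$. This bounds $|u(0)-b|$ and the last term of $\En(\ell)$. The other terms of $\En(\ell)$ are monotone in $\ell$.
\end{proof}

\subsection{Localization of the Energy}
We now evaluate the gain~\eqref{gain} for $q=q_0$. In this case $\sigma^q$ equals
\[ \sigma:=\chi\,\nu-\nu(\chi)\,q_0\:, \]
a measure of total mass zero. The next lemma says that the first variation of the energy is positive, up to small errors and a term which involves only $\Tl$.

\begin{Lemma} \label{lemloc}
Let $0<\delta\le1/100$ and $T:=\delta R^2\ge1$. On $\Reg'$ we have $D_G(\sigma,\sigma)\le CE$ and
\beq \label{garding}
\Big|D_G(\sigma,\nu)-c_0\int_1^Tt^{\alpha-1}\int\chi\,\nu_t^2\,dx\,dt\Big|\le C\big(\delta^{1/2}+\delta^{\alpha/2}\big)E+C_\delta\,R^s\,\Tl^2\:.
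\eeq
In particular, $D_G(\sigma,\nu)\ge-CE$.
\end{Lemma}
\begin{proof}
For a function $f$ of $(t,x)$, let $\|f\|_*^2:=\int_1^Tt^{\alpha-1}\int e^{|x|/R}f^2\,dx\,dt$. By~\eqref{commutator} and Lemma~\ref{lemreg}\,(b), for $t\le T$,
\[ |\sigma_t-\chi\nu_t|\le Ce^{-|x|/R}\big(\delta^{1/2}\,\gamma_t*|\nu_{t/2}|+aR^{s-d}\big)\:. \]
We use $(\gamma_t*|\nu_{t/2}|)^2\le\gamma_t*\nu_{t/2}^2$, Lemma~\ref{lemreg}\,(c) and the identity $a^2R^{2s-d}\,T^\alpha=\delta^\alpha E$ to obtain
\beq \label{starnorm}
\|\sigma_t-\chi\nu_t\|_*^2\le C(\delta+\delta^\alpha)E\:,\qquad\|\chi\nu_t\|_*^2\le CE\:.
\eeq
Next, \eqref{product}, \eqref{K1} and~\eqref{K2} show that
\beq \label{sigmaT}
|\sigma_{T/2}(x)|+|\sigma_T(x)|\le C_\delta\,R^{s-d}\,e^{-|x|/R}\,\Tl\:.
\eeq
As $\sigma$ has total mass zero and $G^T*\nu=\gamma_T*V^T$,
\[ D_G(\sigma,\nu)=c_0\int_1^Tt^{\alpha-1}\langle\sigma_t,\nu_t\rangle_{L^2}\,dt+\int\sigma_T\,(V^T-b)\,dx\:. \]
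The last integral is at most $C_\delta R^s\Tl^2$ in modulus, by~\eqref{sigmaT} and~\eqref{K2}. In the first integral we replace $\sigma_t$ by $\chi\nu_t$. By the Schwarz inequality, \eqref{starnorm} and Lemma~\ref{lemreg}\,(c), the error is at most $C(\delta^{1/2}+\delta^{\alpha/2})E$. This proves~\eqref{garding}.

For the remaining claims we take $\delta=1/100$. The lower bound on $D_G(\sigma,\nu)$ follows from~\eqref{garding} and $\Tl\le Ca$. In the formula~\eqref{DG} for $D_G(\sigma,\sigma)$, the range $t\le T$ contributes at most $CE$ by~\eqref{starnorm}. For $t\ge T$ we have $\|\sigma_t\|_2\le Ct^{-d/4}\|\sigma_{T/2}\|_1\le Ct^{-d/4}aR^s$. This range contributes at most $Ca^2R^{2s}\,T^{-s/2}\le CE$.
\end{proof}

\subsection{Flatness of the Potential}
In the Euler-Lagrange equations of~\cite{fl}, the potential is nowhere smaller than the Lagrange multiplier. The following lemma is the counterpart at positive temperature.

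\begin{Lemma} \label{lemlower}
Let $0<\varepsilon\le1$ and $\Lambda\ge1$. If $\eta$ is sufficiently small, depending on $\varepsilon$ and $\Lambda$, then every probability density $q\le\Lambda R^{-d}\tau$ satisfies
\[ \PP\Big(\Reg'\cap\big\{S(q)\le\Lambda R^d\big\}\cap\Big\{\int U\,q\,dx\le b-\varepsilon a\Big\}\Big)\le e^{-c_{\varepsilon,\Lambda}\,\beta E}\:. \]
\end{Lemma}
\begin{proof}
Consider a configuration in this event. By Lemma~\ref{lemreg}\,(b) and~\eqref{adm}, we have $cR^d\le\omega(\chi)\le CR^d$ for small $\eta$. The bounds on $S(q)$ and $S(q_0)$ imply $\int|k*\nu|\,(q+q_0)\le C_\Lambda$. Since $a\ge\eta^{-1/2}$, it follows for small $\eta$ that
\[ D_G(q_0-q,\nu)=\int u\,(q_0-q)\,dx\ge\varepsilon a/2\:. \]
We insert $\sigma^q=\sigma+\omega(\chi)(q_0-q)$ into~\eqref{gain}. Lemma~\ref{lemloc} and~\eqref{Dqq} give
\[ \Gamma(\theta,q)\ge c\,\theta\,\varepsilon aR^d-C\theta E-C_\Lambda\,\theta^2R^{2d-s}\:. \]
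Let $\theta=\kappa\,aR^{s-d}$ with $0<\kappa\le1$. Then $\theta\le\kappa\,\eta^{1/2}\le1$ and
\[ \Gamma(\theta,q)\ge\kappa\,\big(c\,\varepsilon-C\eta^{1/2}-C_\Lambda\kappa\big)E\:. \]
For suitable $\kappa=\kappa(\varepsilon,\Lambda)$ and small $\eta$, the right side is at least $2c_{\varepsilon,\Lambda}E$. Proposition~\ref{prpEL} and the last inequality in~\eqref{adm} give the result.
\end{proof}

Since $b$ is a mean value of $U$, this one-sided bound forces the potential to be almost constant.
\begin{Lemma} \label{lemflat}
Let $\varepsilon>0$. If $\eta$ is sufficiently small, depending on $\varepsilon$, then
\[ \PP\big(\Reg'\cap\{\Tl>\varepsilon a\}\big)\le C_\varepsilon\,e^{-c_\varepsilon\beta E}\:. \]
\end{Lemma}
\begin{proof}
Let $J:=R^{-d}\int\chi\,(U-b)_-\,dx$, where $(\cdot)_-$ is the negative part. From $\int(U-b)\,q_0=0$ we get $\int|U-b|\,q_0\le CJ$. If $K\ge1$ and $KR\le L$, then $q_0\ge c\,e^{-K^2/2}R^{-d}$ on $B_{KR}$. Hence, by Lemma~\ref{lemreg}\,(a),
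\[ \Tl\le Ce^{K^2/2}J+CK^{-\alpha}a\qquad\text{on } \Reg'\:. \]
We fix $K$ so large that the last term is at most $\varepsilon a/2$. It remains to make $J/a$ smaller than a prescribed number.

Let $K'\ge1$ and $\delta,\varepsilon',\kappa\in(0,1)$ be parameters. We cover $B_{K'R}$ by disjoint cubes $P\subset B_{2K'R}$ of diameter $\kappa R$, whose number depends only on $d$, $K'$ and $\kappa$. For small $\eta$ they lie in $B_L$, and $T:=\delta R^2\ge1$. By Lemma~\ref{lemreg}\,(b), there is $\Lambda=\Lambda(K',\kappa)$ such that each density $q=1_P/|P|$ satisfies $q\le\Lambda R^{-d}\tau$ and, on $\Reg'$, also $S(q)\le\Lambda R^d$. We apply Lemma~\ref{lemlower} to each cube. After removing from $\Reg'$ an event of probability at most $C'e^{-c'\beta E}$, where $c',C'$ depend only on the parameters, we have $\fint_PU>b-\varepsilon'a$ for all $P$. For $x\in P$ it follows that
\[ (U(x)-b)_-\le\varepsilon'a+|k^T*\nu(x)|+\fint_P|k^T*\nu|+\kappa R\,\sup_P|\nabla G^T*\nu|\:. \]
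We integrate over the cubes and use Lemma~\ref{lemreg}\,(d) and~\eqref{K2}. Outside $B_{K'R}$ we use Lemma~\ref{lemreg}\,(a). This gives
\[ J/a\le C\,K'^{-\alpha}+C_{K'}\big(\varepsilon'+\delta^{\alpha/2}+\eta^{1/2}\big)+C_{K',\delta}\,\kappa\:. \]
The right side is as small as desired if we choose first $K'$, then $\varepsilon'$ and $\delta$, then $\kappa$, and finally $\eta$.
\end{proof}

\subsection{Descent to the Microscopic Scale} \label{secdescent}
\begin{Prp} \label{prpstep}
There is $\eta_0>0$, depending only on $d,s,M$, such that every $\eta_0$-admissible pair satisfies
\[ \PP\big(\Reg(2R,2^dE)\setminus\Reg(R,E)\big)\le Ce^{-c\beta E}\:. \]
\end{Prp}
\begin{proof}
The event in question is $\Reg'\cap\{\En(R)>E\}$. Let $\delta\le1/100$ and $\varepsilon>0$ be constants to be chosen. By Lemma~\ref{lemflat}, we may restrict attention to configurations with $\Tl\le\varepsilon a$. For these, \eqref{K2} and Lemma~\ref{lemreg}\,(b) give
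\beq \label{smallpart}
\omega(B_R)+\int_{\delta R^2}^{R^2}t^{\alpha-1}\int_{B_R}\nu_t^2\,dx\,dt+R^s\Big(\fint_{B_R}|U-b|\Big)^2\le\big(C\eta_0+C_\delta\,\varepsilon^2\big)E\:.
\eeq
If the right side is at most $E/2$, then the rest of $\En(R)$ exceeds $E/2$. Since $\chi\ge e^{-1/2}$ on $B_R$ and $k\ge cg$ on the unit ball, this implies
\[ \frac12\sum_{i\ne j}\chi(x_i)\,k(x_i-x_j)+c_0\int_1^{\delta R^2}t^{\alpha-1}\int\chi\,\nu_t^2\,dx\,dt\ge c_1E\:, \]
where $c_1>0$ depends only on $d$ and $s$. We now choose $\delta$, then $\varepsilon$ and then $\eta_0$ so small that $\delta R^2\ge1$, that the right side of~\eqref{smallpart} is at most $E/2$, and that the right side of~\eqref{garding} is at most $c_1E/2$. Lemma~\ref{lemloc} then yields
\[ \Gamma(\theta,q_0)\ge\theta\,c_1E/2-C\theta^2E\:. \]
For a small constant $\theta$, this is at least $cE$. We know that $q_0\le CR^{-d}\tau$ and $S(q_0)\le CR^d$. After decreasing $\eta_0$ once more, the claim follows from Proposition~\ref{prpEL} and~\eqref{adm}.
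\end{proof}

\begin{Corollary} \label{corregular}
There is $\eta_1\in(0,\eta_0]$, depending only on $d,s,M$, such that for all $z\in B_L$ and all $\eta_1$-admissible pairs, $\PP\big(\Reg_z(R,E)\big)\ge1-e^{-c\beta E}$.
\end{Corollary}
\begin{proof}
Set $R_j=2^jR$ and $E_j=2^{jd}E$, and let $n$ be the first index with $R_n>\eta_0L$. The pairs $(R_j,E_j)$ with $j<n$ are $\eta_0$-admissible. Moreover, $E_n\ge\eta_1^{-1}\eta_0^d\,(1+1/\beta)N/M$. For small $\eta_1$, Lemma~\ref{lemglobal} shows that $\Reg_z(R_n,E_n)$ fails with probability at most $e^{-c\beta E_n}$. By Proposition~\ref{prpstep}, the event $\Reg_z(R,E)$ therefore fails with probability at most $C\sum_{j\ge0}e^{-c\beta E_j}$. As $\beta E\ge1/\eta_1$, this is at most $e^{-c\beta E/2}$ for small $\eta_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmlocal}]
Fix $\eta\in(0,\eta_1]$. Let $\ell\ge r_\beta$ and $E\ge C_*(1+1/\beta)\,\ell^d$ with a large constant $C_*$, and set
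\beq \label{Rchoice}
R:=\max\big(\ell,(E/\eta)^{1/(2d-s)}\big)\:.
\eeq
Then $E\le\eta R^{2d-s}$. Since $E\ge C_*\,r_\beta^{2d-s}$, we also have
\[ \frac{E}{(1+1/\beta)R^d}\ge\min\Big(C_*,\ \eta\,(C_*/\eta)^{(d-s)/(2d-s)}\Big)\:, \]
and the right side tends to infinity with $C_*$. For large $C_*$ there are thus two cases.
\begin{itemize}[leftmargin=2.5em]
\item[(I)] $R\le\eta L$. Then $(R,E)$ is $\eta$-admissible, and Corollary~\ref{corregular} applies.
\item[(II)] $R>\eta L$. Then $E$ is a large multiple of $(1+1/\beta)N$, and $\PP(\Et>E)\le e^{-\beta E/4}$.
\end{itemize}
By Lemma~\ref{lemreg}\,(e) in case~(I) and by~\eqref{globalbound} in case~(II), we get $\PP(\En_z(\ell)>CE)\le e^{-c\beta E}$. After renaming the constants, this is~\eqref{locallaw}.

For~\eqref{linstat}, we apply~\eqref{locallaw} to all pairs $(2^jR,2^{jd}E)$. This shows that $\Reg_z(R,E)$ holds with probability at least $1-e^{-c\beta E}$. The derivation of~\eqref{growth} used only regularity and not admissibility. With $z$ as the origin, it gives $\Tl(R,b_R)\le C\sqrt{E/R^s}$ on this event. Now~\eqref{K1} completes the proof.
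\end{proof}

\subsection{Bounds for the Potential and the Correlation Functions} \label{secpot}
In Lemma~\ref{lemlower}, the density $q$ may be located far away. This allows us to compare the local Lagrange multipliers at any two points of the bulk.

\begin{Thm} \label{thmpot}
For every Riesz system, all $z,z'\in B_L$ and all $y\ge C\,r_\beta^{\,d-s/2}$,
\[ \PP\big(\Nl(z)+|u(z)-u(z')|>y\big)\le e^{-c\beta y^2}\:. \]
\end{Thm}
\begin{proof}
Let $\eta\le\eta_1$ be a small constant, let $E\ge C_*\,r_\beta^{2d-s}$, and define $R$ by~\eqref{Rchoice} with $\ell=r_\beta$. Since $\beta E\ge C_*$ is large, it suffices to show that $\Nl(z)+|u(z)-u(z')|\le C\sqrt E$ outside an event of probability $Ce^{-c\beta E}$. In case~(II) this follows from~\eqref{globalbound}.

In case~(I) we may assume that $\Reg_z(R,E)$ and $\Reg_{z'}(R,E)$ both hold. Let $q_0,b$ and $q_0',b'$ be the objects of \S\ref{secreg} for the centers $z$ and $z'$. We apply Lemma~\ref{lemlower} at the center $z$, with $\varepsilon=1$ and $q=q_0'$. By Lemma~\ref{lemreg}\,(b), used at both centers, we may take $\Lambda=C$. We conclude that $b'>b-a$ outside an event of probability $e^{-c\beta E}$. Exchanging $z$ and $z'$, we get $|b-b'|\le a\le\sqrt E$. Lemma~\ref{lemreg}\,(e) gives the claim.
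\end{proof}

{\em From now on, constants may also depend on $\beta$.} Theorem~\ref{thmpot} implies that
\beq \label{subgauss}
\EE\exp\big(p\,\Nl(z)+p\,|u(z)-u(z')|\big)\le e^{Cp^2}\qquad\text{for } p\ge1\text{ and } z,z'\in B_L\:.
\eeq
For an $n$-tuple $x=(x_1,\ldots,x_n)$ and a finite configuration $\omega'$, we write $\delta_x:=\sum_i\delta_{x_i}$ and
\[ H(x\,|\,\omega'):=\sum_{i<j}g(x_i-x_j)+\sum_ig*(\omega'-m)(x_i)\:. \]
Let $n\le N$, let $q$ be a bounded probability density on $B_L$, and let $f\ge0$ be measurable on $B_L^n\times\Conf$. Then
\beq \label{exchange}
\EE\sum_{y\in\omega^n}^{\ne}f(y,\omega-\delta_y)=\EE\sum_{y\in\omega^n}^{\ne}q^{\otimes n}(y)\,\frac{\int f(x,\omega-\delta_y)\,e^{-\beta H(x\,|\,\omega-\delta_y)}\,dx}{\int q^{\otimes n}(x)\,e^{-\beta H(x\,|\,\omega-\delta_y)}\,dx}\:.
\eeq
Indeed, fix $n$ labels and condition on the configuration $\omega'$ of the other particles. The chosen particles then have a density proportional to $e^{-\beta H(\cdot\,|\,\omega')}\tau^{\otimes n}$. Hence the corresponding summands on the two sides have the same conditional expectation.

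\begin{Corollary} \label{corcorr}
For every Riesz system and all $n\le N$, the correlation function satisfies
\[ \rho_n(x_1,\ldots,x_n)\le e^{Cn^2}\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)\Big)\qquad\text{on } B_L^n\:. \]
\end{Corollary}
\begin{proof}
We use~\eqref{exchange} with $q=1_{B_1}/|B_1|$ and apply Jensen's inequality to the denominator. If $\omega'$ arises from $\omega$ by removing $n$ points, then
\[ g*(\omega'-m)\ge u-nG(0)-C\qquad\text{and}\qquad\int g*(\omega'-m)\,q\le\int u\,q+C\Nl(0)\:. \]
Moreover, $D_g(q,q)\le C$ and $\omega(q)^n\le e^{Cn\Nl(0)}$. It follows that
\[ \rho_n(x)\,e^{\beta\sum_{i<j}g(x_i-x_j)}\le e^{Cn^2}\,\EE\exp\Big(Cn\,\Nl(0)+\beta\sum_i\int\big(u(y)-u(x_i)\big)\,q(y)\,dy\Big)\:. \]
By the inequalities of H\"older and Jensen and by~\eqref{subgauss}, the expectation is at most $e^{Cn^2}$.
\end{proof}

\section{Gibbs Measures in Infinite Volume} \label{secinf}
\subsection{Construction of the Limit} \label{seclimit}
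Consider a sequence of Riesz systems with the same $M$ and $\beta$ and with $N\to\infty$. Then $L\to\infty$. By~\eqref{subgauss}, the expected number of particles in any compact set stays bounded, so the laws of $\omega$ are tight. Along a subsequence, they converge weakly to a point process $\PP_\infty$, and the backgrounds converge in the weak* topology of $L^\infty$ to a function $m$ with $1/M\le m\le M$. We call any such pair $(\PP_\infty,m)$ a {\em limit Riesz gas}, and we again write $\nu=\omega-m$.

We fix $\vartheta\in C_c^\infty(B_2;[0,1])$ with $\vartheta=1$ on $B_1$ and set $\vartheta_R:=\vartheta(\cdot/R)$. All limits $R\to\infty$ are taken along the powers of two.

\begin{Def} \label{defren}
A function $W(\cdot,\omega):\R^d\to(-\infty,\infty]$ is the {\bf renormalized potential} of $\omega\in\Conf$ if there are real numbers $\mu_R$ such that
\begin{align}
&W(x,\omega)=\lim_{R\to\infty}\Big(\int g(x-y)\,\vartheta_R(y)\,d\nu(y)-\mu_R\Big)\quad\text{locally uniformly in } x\:, \label{Wlim}\\
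&\lim_{R\to\infty}\frac{1}{m(\vartheta_R)}\int\vartheta_R(x)\,e^{-\beta W(x,\omega)}\,dx=1\:. \label{Wnorm}
\end{align}
\end{Def} \noindent
On a compact set, the functions in~\eqref{Wlim} have the same singularities for all large $R$, and uniform convergence refers to their differences. Condition~\eqref{Wlim} determines $W$ up to an additive constant, which is fixed by~\eqref{Wnorm}. Thus the renormalized potential is unique if it exists.

\begin{Thm}[\bf Gibbs property] \label{thmgibbs}
Let $d\ge1$, $0<s<d$ and $\beta>0$. Every limit Riesz gas has the following properties.
\begin{enumerate}[leftmargin=2.5em]
\item[\rm (a)] There is a Borel set of full measure, invariant under adding or removing a point, on which the renormalized potential $W$ exists and satisfies~\eqref{cocycle}.
\item[\rm (b)] The equation~\eqref{GNZ} and the grand-canonical DLR equations~\eqref{DLR} hold for $W$.
\item[\rm (c)] For every bounded Borel set $A$, the conditional law of $\omega|_A$ given $\omega|_{A^c}$ is almost surely equivalent to the Poisson process on $A$. In particular, $\PP_\infty$ is not number rigid.
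\item[\rm (d)] The correlation functions exist, and for all $n\ge1$,
\[ e^{-Cn}\le\rho_n(x_1,\ldots,x_n)\,\exp\Big(\beta\sum_{i<j}g(x_i-x_j)\Big)\le e^{Cn^2}\:. \]
\item[\rm (e)] For $\varphi\in C_c^\infty(\R^d)$ and $p,R\ge1$ we have $\|\nu(\varphi(\cdot/R))\|_{L^p(\PP_\infty)}\le C_{p,\varphi}\,R^s$.
\end{enumerate}
\end{Thm} \noindent
The proof occupies the next two subsections.

\subsection{Convergence of the Potential} \label{secren}
For $\omega\in\Conf$ and a given background, we define
\[ v_R(x):=\int\big(G(x-y)-G(y)\big)\,\vartheta_R(y)\,d\nu(y)\:,\qquad h_R:=v_R+k*(\vartheta_R\nu)\:. \]
Thus $h_R$ equals $g*(\vartheta_R\nu)$ up to a constant. When the limits as $R\to\infty$ exist, we denote them by $v$ and $h$. In a finite system, $v=u-u(0)$ and $h=U-u(0)$.

\begin{Lemma} \label{lemtail}
Consider a Riesz system, and let $p\ge1$ and $1\le R\le\sqrt L$. For every Schwartz function $\varphi$ we have $\|\nu(\varphi(\cdot/R))\|_{L^p(\PP)}\le C_{p,\varphi}R^s$. If $1\le\ell\le R/2$, then
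\beq \label{tail}
\Big\|\sup_{B_\ell}\big(|v-v_R|+|h-h_R|\big)\Big\|_{L^p(\PP)}\le C_p\,\frac\ell R\:.
\eeq
\end{Lemma}
\begin{proof}
Let $\bar b:=\fint_{B_L}u$. We first show that
\beq \label{Tmoment}
\|\Tl(R,\bar b)\|_{L^p(\PP)}\le C_p\:.
\eeq
The weight $w_R$ varies by a bounded factor on unit balls. Hence the part of $\Tl(R,\bar b)$ coming from $B_L$ is at most $\int_{B_L}(|u-\bar b|+C+C\Nl)\,w_R\,dx$, which is bounded in $L^p$ by~\eqref{subgauss}. By~\eqref{globalbound}, the remaining part is at most $C(R/L)^{2\alpha}L^{-s/2}\Et^{1/2}$. By Lemma~\ref{lemglobal}, its $L^p$-norm is at most $C_pR^{2\alpha}L^{-\alpha}\le C_p$. This proves~\eqref{Tmoment}, and the first claim follows from~\eqref{K1}.

Let $0<|x|<\ell$. As $k$ decays like a Gaussian, the function $k*((1-\vartheta_R)\nu)$ is bounded on $B_\ell$ by $Ce^{-R}(1+\Nl(0))$. Up to errors of this size, both $v(x)-v_R(x)$ and $h(x)-h_R(x)$ are therefore equal to the $\nu$-integral of
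\[ \big(1-\vartheta_R(y)\big)\big(g(x-y)-g(y)\big)=G^{R^2}(x-y)-G^{R^2}(y)+\frac{|x|}{R}\,R^{-s}\,\varphi_{x/R}\Big(\frac yR\Big)\:. \]
Here we used the scaling relation $G^{R^2}=R^{-s}G(\cdot/R)$ and set
\[ \varphi_\xi(y):=\frac1{|\xi|}\Big[\big(1-\vartheta(y)\big)\big(k(\xi-y)-k(y)\big)-\vartheta(y)\big(G(\xi-y)-G(y)\big)\Big]\:. \]
The functions $\varphi_\xi$ with $0<|\xi|\le1/2$ form a bounded subset of Schwartz space. By~\eqref{K1} and the gradient bound in~\eqref{K2}, the integral is at most $C(|x|/R)\,\Tl(R,\bar b)$ in modulus. Now~\eqref{Tmoment} gives~\eqref{tail}.
\end{proof}

In what follows, $\EE$ refers to $\PP_\infty$, and $q_\ell:=\vartheta_\ell/\int\vartheta_\ell$.
\begin{Prp} \label{prplimit}
For a limit Riesz gas, $v_R$ and $h_R$ almost surely converge locally uniformly, and $h=v+k*\nu$. Moreover,
\beq \label{subgaussinf}
\EE\,e^{p\Nl(x)}+\EE\,e^{p|v(x)|}\le e^{Cp^2}\qquad\text{for all } p\ge1\text{ and } x\in\R^d\:.
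\eeq
If $\ell\ge1$ and $f$ is bounded and measurable, with $f(x,\cdot)=0$ for $x\notin B_\ell$, then
\beq \label{exchangeinf}
\EE\sum_{x\in\omega}f(x,\omega-\delta_x)=\EE\sum_{y\in\omega}q_\ell(y)\,\frac{\int f(x,\omega-\delta_y)\,e^{-\beta h(x,\omega-\delta_y)}\,dx}{\int q_\ell(x)\,e^{-\beta h(x,\omega-\delta_y)}\,dx}\:.
\eeq
\end{Prp}
\begin{proof}
We regard the functionals below as functions of the pair $(\omega,m)$, where the backgrounds $0\le m\le M$ carry the weak* topology. Since $\Nl(x)$ is lower semi-continuous, its bound in~\eqref{subgauss} passes to the limit. The functional $\sup_{B_\ell}|v_{2R}-v_R|$ is continuous. By~\eqref{tail}, its expectation under $\PP_\infty$ is at most $C\ell/R$ for $R\ge2\ell$. These bounds are summable over the dyadic $R$. Thus $v_R$ converges almost surely and locally uniformly, and so does $h_R$ because $\Nl(0)<\infty$. The approximation~\eqref{tail} is uniform for large $N$. Hence $v(x)$ in the finite systems converges in law to $v(x)$ under $\PP_\infty$ (see~\cite[Theorem~3.2]{billingsley}), and~\eqref{subgaussinf} follows from~\eqref{subgauss}.

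Both sides of~\eqref{exchangeinf} integrate $f$ against a finite measure on $B_\ell\times\Conf$, so we may assume that $f$ is continuous on $\R^d\times\Conf$. In the finite systems with $L\ge2\ell$, the identity is the case $n=1$ of~\eqref{exchange}, since additive constants cancel in the quotient. The quotient is bounded by $\|f\|_\infty\int\vartheta_\ell$. If $h$ is replaced by $h_R$ with $R\ge4\ell$, it changes by at most $C_{f,\ell}\sup_{B_{2\ell}}|h-h_R|$. The difference $h-h_R$ is the same for $\omega$ and $\omega-\delta_y$. As $R\to\infty$, the resulting error in~\eqref{exchangeinf} tends to zero. This holds uniformly for large $N$ by~\eqref{tail}, and for $\PP_\infty$ by dominated convergence. After the replacement, the sums on both sides are continuous functions of $(\omega,m)$, because $e^{-\beta k}$ is bounded and continuous. They are dominated by $C_{f,\ell}\,\Nl(0)$ and hence uniformly integrable. We can thus let first $N\to\infty$ and then $R\to\infty$.
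\end{proof}

\subsection{Derivation of the DLR Equations} \label{secDLR}
Let $\Omega_1$ be the set of all $\omega$ for which $\Nl(0)<\infty$, the functions $v_R$ converge locally uniformly, and $\int e^{-\beta h}\,dx=\infty$. For such $\omega$ the function $e^{-\beta h}$ is locally bounded, and
\beq \label{hcocycle}
h(x,\omega+\delta_y)=h(x,\omega)+g(x-y)-G(y)\:.
\eeq
Since $g$ tends to zero at infinity, $\Omega_1$ is invariant under adding or removing a point. For the same reason, the {\em approximate activities}
\[ \z_R(\omega):=\frac{m(q_R)}{\int q_R\,e^{-\beta h(\cdot,\omega)}\,dx} \]
have the property that
\beq \label{zratio}
\lim_{R\to\infty}\frac{\z_R(\omega+\delta_y)}{\z_R(\omega)}=e^{-\beta G(y)}\qquad\text{for all } \omega\in\Omega_1\text{ and } y\in\R^d\:.
\eeq

\begin{Lemma} \label{lemactivity}
We have $\EE\,\z_R^{\,p}+\EE\,\z_R^{-p}\le e^{Cp^2}$ for all $p,R\ge1$, and $\PP_\infty(\Omega_1)=1$. Let $r\ge1$, and let $f(x,\omega)$ be a bounded measurable function which vanishes for $x\notin B_r$ and depends on $\omega$ only through $\omega|_{B_r}$. Then
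\beq \label{approxGNZ}
\EE\sum_{x\in\omega}f(x,\omega-\delta_x)=\lim_{R\to\infty}\EE\Big[\z_R\int f(x,\omega)\,e^{-\beta h(x,\omega)}\,dx\Big]\:.
\eeq
\end{Lemma}
\begin{proof}
From $h\ge v-C$ and Jensen's inequality, we get
\[ \z_R^{-1}\le C\int q_R\,e^{-\beta v}\,dx\qquad\text{and}\qquad\z_R\le M\exp\Big(\beta\int q_R\,v\,dx+C\fint_{B_{2R}}\Nl\,dx\Big)\:. \]
The moment bounds now follow from~\eqref{subgaussinf}. If $\int e^{-\beta h}<\infty$, then $\z_R\to\infty$. By Fatou's lemma this has probability zero, so that $\PP_\infty(\Omega_1)=1$.

Let $\psi:=e^{-\beta h(\cdot,\omega)}$, and for $y\in\omega$ let $\psi_y:=e^{\beta G(y)}e^{-\beta h(\cdot,\omega-\delta_y)}$. By~\eqref{hcocycle} we have $\psi=\psi_y\,e^{-\beta g(\cdot-y)}$. Since $k\ge0$ and $G$ is bounded,
\[ \psi\le\psi_y\le Ce^{-\beta v}\qquad\text{and}\qquad\psi_y-\psi\le Ce^{-\beta v}\min\big(1,g(\cdot-y)\big)\:. \]
By~\eqref{exchangeinf}, for $R\ge r$ the left side of~\eqref{approxGNZ} equals
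\[ \EE\sum_{y\in\omega}q_R(y)\,\frac{\int f(x,\omega-\delta_y)\,\psi_y(x)\,dx}{\int q_R\,\psi_y\,dx}\:. \]
We make three replacements in this expression. First, we replace the denominator by $\int q_R\psi$. By the Schwarz inequality, its reciprocal changes by at most
\[ C\,\z_R^2\,\Big(\int q_R\,e^{-2\beta v}\Big)^{1/2}\sup_{y\in\R^d}\Big(\int q_R\min\big(1,g(\cdot-y)\big)^2\Big)^{1/2}\:, \]
and the last factor is deterministic and tends to zero. Second, we replace the numerator by $\int f(x,\omega)\,\psi(x)\,dx$. It changes by at most $C_{f,r}(1+|y|)^{-s}\int_{B_r}e^{-\beta v}$, and $\sum_{y\in\omega}q_R(y)(1+|y|)^{-s}$ tends to zero in every $L^p$ by~\eqref{subgaussinf}. Third, we replace $\omega(q_R)$ by $m(q_R)$. The first estimate of Lemma~\ref{lemtail} passes to the limit $N\to\infty$ and shows that the difference is $O(R^{s-d})$ in every $L^p$. In each of the three steps, all remaining factors are bounded in every $L^p$, uniformly in $R$. By H\"older's inequality the errors tend to zero, which proves~\eqref{approxGNZ}.
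\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgibbs}]
Part~(e) follows from Lemma~\ref{lemtail}, because $\nu(\varphi(\cdot/R))$ is a continuous function of $(\omega,m)$.

The sequence $(\z_R)$ is bounded in $L^2(\PP_\infty)$. By weak compactness and Mazur's lemma, there are finite convex combinations $\z^{(n)}$ of the functions $\z_R$ with $R\ge2^n$ which converge in $L^2$ and almost surely to a function $\z$. Convexity and Fatou's lemma give $\EE\,\z^p+\EE\,\z^{-p}\le e^{Cp^2}$. Let $\Omega_2$ be the set of all $\omega\in\Omega_1$ for which $\z^{(n)}(\omega)$ has a limit $\z(\omega)\in(0,\infty)$. It has full measure. By~\eqref{zratio}, it is invariant under adding or removing a point, and $\z(\omega+\delta_y)=e^{-\beta G(y)}\z(\omega)$. On $\Omega_2$ we define
\[ W(x,\omega):=h(x,\omega)-\beta^{-1}\log\z(\omega)\:. \]
Then~\eqref{Wlim} holds by construction, and~\eqref{cocycle} follows from~\eqref{hcocycle}. Since $e^{-\beta W}\le C\z\,e^{-\beta v}$,
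\beq \label{Wmoment}
\EE\,e^{-p\beta W(x,\omega)}\le e^{Cp^2}\qquad\text{for all } p\ge1\text{ and } x\in\R^d\:.
\eeq
Taking convex combinations in~\eqref{approxGNZ}, we obtain~\eqref{GNZ} for the functions $f$ of Lemma~\ref{lemactivity}. A monotone class argument extends it to all measurable $f\ge0$.

We next verify~\eqref{Wnorm}. Let $Y_R:=\int\vartheta_R\,e^{-\beta W}\,dx$. By~\eqref{GNZ} and~\eqref{cocycle},
\begin{align*}
\EE\,\omega(\vartheta_R)^2&=\EE\big[\omega(\vartheta_R)\,Y_R\big]+\EE\int\vartheta_R^2\,e^{-\beta W}\,dx\:,\\
\EE\big[\omega(\vartheta_R)\,Y_R\big]&=\EE\iint\vartheta_R(x)\,\vartheta_R(y)\,e^{-\beta W(x,\omega)-\beta W(y,\omega)-\beta g(x-y)}\,dx\,dy\:.
\end{align*}
Expanding the square and using~\eqref{Wmoment}, we find
\[ \EE\big(\omega(\vartheta_R)-Y_R\big)^2\le CR^d+C\iint\vartheta_R(x)\,\vartheta_R(y)\,\big(1-e^{-\beta g(x-y)}\big)\,dx\,dy\le CR^{2d-s}\:. \]
Together with~(e), this gives $\EE(Y_R/m(\vartheta_R)-1)^2\le C(R^{-s}+R^{2s-2d})$, which is summable over the dyadic $R$. Hence~\eqref{Wnorm} holds almost surely. It is equivalent to $\z_R\to\z$. By~\eqref{zratio}, the subset of $\Omega_2$ on which it holds is again invariant under adding or removing a point. This proves~(a).

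Iterating~\eqref{GNZ} and using~\eqref{cocycle}, we get for all $n\ge1$
\beq \label{GNZn}
\EE\sum_{x\in\omega^n}^{\ne}f(x,\omega-\delta_x)=\EE\int f(x,\omega)\,e^{-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iW(x_i,\omega)}\,dx\:.
\eeq
Let $A$ be a bounded Borel set, and let $F\ge0$ be measurable on $\Conf$. We choose $f(x,\omega)=1_{A^n}(x)\,1_{\{\omega(A)=0\}}\,F(\omega+\delta_x)/n!$ and sum over $n$ to obtain
\[ \EE F=\EE\Big[1_{\{\omega(A)=0\}}\sum_{n\ge0}\frac1{n!}\int_{A^n}F(\omega+\delta_x)\,e^{-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iW(x_i,\omega)}\,dx\Big]\:. \]
On the right, $\omega$ is the exterior part of the configuration $\omega+\delta_x$. This formula therefore identifies the conditional law in $A$ as~\eqref{DLR}, which proves~(b). The function $W(\cdot,\omega|_{A^c})$ is bounded below on $A$ and finite almost everywhere. Thus the weight~\eqref{DLR} is integrable and almost surely positive with respect to the Poisson process. This is~(c).

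Finally, \eqref{GNZn} shows that the expression in~(d) equals $\EE\exp(-\beta\sum_iW(x_i,\omega))$. The upper bound follows from H\"older's inequality and~\eqref{Wmoment}. In particular $\rho_1\le C$, so that
\[ \EE\,W(x,\omega)\le\EE|v(x)|+(k*\rho_1)(x)+\beta^{-1}\EE\,\z^{-1}\le C\:. \]
Jensen's inequality gives the lower bound.
\end{proof}

\begin{Corollary}
For all $d\ge1$, $0<s<d$ and $\beta>0$, there is a translation invariant point process of intensity one which has the properties {\rm (a)--(e)} of Theorem~\ref{thmgibbs} with $m=1$.
\end{Corollary}
\begin{proof}
Take jellium in the ball $B_{4L}$ of volume $N$, translated by an independent vector which is uniformly distributed in $B_L$. This is a mixture of Riesz systems with a common parameter $M$ and with background one on $B_{2L}$. Any limit as $N\to\infty$ is translation invariant. The proof of Theorem~\ref{thmgibbs} used the finite systems only through~\eqref{subgauss}, \eqref{exchange} and Lemma~\ref{lemtail}, and these statements are preserved by mixtures. The intensity equals one by~(e).
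\end{proof}

\appendix
\section{Estimates for the Kernels} \label{app}
\begin{proof}[Proof of Lemma~\ref{lemkernel}]
Let $\varphi$ be a Schwartz function and $\psi:=(-\Delta)^\alpha\varphi$, so that $\hat\psi=|\xi|^{2\alpha}\hat\varphi$. We decompose $\hat\psi$ smoothly into a Schwartz function and pieces supported where $|\xi|\approx2^{-j}$, $j\ge0$. The inverse transform of the $j$-th piece is bounded by $C_\varphi\,2^{-j(d+2\alpha)}(1+2^{-j}|x|)^{-2d-1}$. Summing over $j$, and arguing in the same way for $\nabla\varphi$, we get
\beq \label{psidecay}
|\psi|+|\nabla\psi|\le C_\varphi\,w_1\:.
\eeq
The constant is controlled by finitely many Schwartz seminorms. We have $\int\psi=0$ and $\hat g=c_2|\xi|^{-2\alpha}$, where $c_2:=c_0\int_0^\infty y^{\alpha-1}e^{-y}dy$. Hence $g*\psi=c_2\varphi$, and Fubini's theorem gives
\[ \nu(\varphi)=c_2^{-1}\int\psi\,(U-b)\,dx\:. \]
By scaling, this proves~\eqref{K1}. Applied to Gaussians, it also gives $t^\alpha|\nu_t|\le C\,w_{\sqrt t}*|U-b|$.

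Next, define $\Phi$ by
\[ \hat\Phi(\xi):=\frac{c_0}{c_2}\,e^{|\xi|^2/2}\int_{|\xi|^2}^\infty y^{\alpha-1}e^{-y}\,dy\:, \]
and let $\Phi^t:=t^{-d/2}\Phi(\cdot/\sqrt t)$. Comparing Fourier transforms, we see that $G^t=\gamma_t*\Phi^t*g$. We may therefore take $V^t:=\Phi^t*U$. At infinity, $\hat\Phi$ decays rapidly with all its derivatives. Near the origin, it is a smooth function plus $|\xi|^{2\alpha}$ times a smooth function. Thus $\Phi=\varphi_1+(-\Delta)^\alpha\varphi_2$ with Schwartz functions $\varphi_1,\varphi_2$. It follows that $\Phi$ and $\gamma_1*\Phi$ satisfy~\eqref{psidecay}. Both have integral one. Altogether,
\[ t^\alpha|\nu_t|+|V^t-b|+|G^t*\nu-b|+\sqrt t\,|\nabla G^t*\nu|\le C\,w_{\sqrt t}*|U-b|\:. \]
For $\delta R^2/4\le t\le R^2$ we have $w_{\sqrt t}(x-y)\le C_\delta(1+|x|/R)^{2d}\,w_R(y)$, because $d+2\alpha\le2d$. This proves~\eqref{K2}.
\end{proof}

\begin{Lemma}
Let $\chi(x)=e^{-|x|^2/2R^2}$, $t>0$ and $\lambda:=R^2/(R^2+t)$. Then
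\beq \label{product}
(\chi\nu)_t(x)=\lambda^{d/2}\,e^{-\lambda|x|^2/2R^2}\,\nu_{\lambda t}(\lambda x)\:.
\eeq
If $t\le R^2/100$, then
\beq \label{commutator}
\big|(\chi\nu)_t(x)-\chi(x)\,\nu_t(x)\big|\le C\,\frac{\sqrt t}{R}\,e^{-|x|/R}\,\big(\gamma_t*|\nu_{t/2}|\big)(x)\:.
\eeq
\end{Lemma}
\begin{proof}
Completing the square gives $\gamma_t(x-y)\,\chi(y)=\lambda^{d/2}e^{-\lambda|x|^2/2R^2}\gamma_{\lambda t}(\lambda x-y)$, and~\eqref{product} follows. Let $\varepsilon=\sqrt t/R\le1/10$ and $X=x/R$, so that $\lambda=1/(1+\varepsilon^2)$. Inserting $\nu_{\lambda t}=\gamma_{(\lambda-1/2)t}*\nu_{t/2}$ into~\eqref{product}, we obtain
\begin{align*}
(\chi\nu)_t(x)&=\int K_\varepsilon(X,y)\,\nu_{t/2}\big(x-\sqrt t\,y\big)\,dy\:,\\
K_\varepsilon(X,y)&:=\lambda^{d/2}\,e^{-\lambda|X|^2/2}\,\gamma_{\lambda-1/2}(y-\lambda\varepsilon X)\:.
\end{align*}
The same integral with $K_0$ in place of $K_\varepsilon$ equals $\chi(x)\,\nu_t(x)$. Since $|y-\lambda\varepsilon X|^2\ge\frac34|y|^2-3\varepsilon^2|X|^2$, we have $K_\varepsilon\le C\exp(-\frac25|X|^2-\frac34|y|^2)$ for all $\varepsilon\in[0,1/10]$. Differentiating in $\varepsilon$ produces a factor bounded by $C(1+|X|^2+|y|^2)$. Hence $|K_\varepsilon-K_0|\le C\varepsilon\,e^{-|X|}\,\gamma_1(y)$, which gives~\eqref{commutator}.
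\end{proof}

\end{document}
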